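\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{natbib}
\usepackage{a4wide}

\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}[Prop]{Lemma}
\newtheorem{Th}[Prop]{Theorem}
\newtheorem{Def}[Prop]{Definition}
\newtheorem{Cor}[Prop]{Corollary}
\newtheorem{As}[Prop]{Assumption}
\newtheorem{Proper}[Prop]{Properties}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cut}{\operatorname{Cut}}
\newcommand{\CutOpt}{\operatorname{CutOpt}}
\newcommand{\Abn}{\operatorname{Abn}}
\newcommand{\SC}{\mathrm{SC}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Imag}{\operatorname{Im}}

\begin{document}
\title{Semiconvexity and the Sub-Riemannian Cut Locus\\ in the Presence of Abnormal Minimizers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

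\begin{abstract}
We show that on every complete sub-Riemannian manifold the cut locus consists exactly of the points near which the squared distance is not semiconvex. This was known for structures without abnormal minimizers and for some Carnot groups. Wherever the distance is Lipschitz in charts, for instance in step two, already bounded second difference quotients at a single point force smoothness around it. Together with explicit counterexamples, this decides four identities proposed by Barilari and Rizzi: one of them is true and three are false.
\end{abstract}

\noindent{\it Key words and phrases:} Cut locus, abnormal minimizers, semiconvex and semiconcave functions, endpoint map, Carnot groups

\vspace{9pt}
\noindent{\it AMS 2020 Subject Classification:} Primary 53C17; Secondary 49J52, 53C22

\section{Introduction, Earlier Work and Main Results}

The cut locus of a point $x$ in a Riemannian or sub-Riemannian manifold is the set where the squared distance from $x$ is not smooth. On a complete Riemannian manifold it can be detected by a one-sided estimate: by \citet[Proposition 2.5]{CMS01}, at every cut point the centered second difference quotients of the squared distance are unbounded from below; see \citet{Gen20} for a refinement. This is why optimal transport maps avoid the cut locus almost everywhere, which in turn underlies the interpolation inequalities of \citet{CMS01}.

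\citet[Section 5.8]{FR10} asked for a sub-Riemannian analog. It was obtained for the free step-two Carnot group with three generators by \citet{MM17}, for Carnot groups of corank one by \citet{BKS19}, and by \citet{BR19} for all \emph{ideal} structures, i.e.\ complete ones without nonconstant abnormal minimizers. Abnormal minimizers create singularities of the opposite sign \citep{MM16}. This led \citet[Section 4.2]{BR19} to ask whether, in general, loss of optimality corresponds to failure of semiconvexity and abnormality to failure of semiconcavity.

We answer these questions in the setting in which they were posed.

\begin{As}\label{as:global}
$M$ is a connected smooth manifold of dimension $n$, with the sub-Riemannian distance $d$ of a bracket generating family of smooth vector fields $X_1,\dots,X_m$, not necessarily linearly independent. The space $(M,d)$ is complete. We fix $x\in M$ and write $c:=\frac12 d(x,\cdot)^2$.
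\end{As}

Minimizers and abnormality are recalled in Section \ref{sec:end}. The words Lipschitz, semiconvex and semiconcave always refer to charts. Thus $c$ is semiconvex on a coordinate ball if $c+\frac C2|\cdot|^2$ is convex there for some $C$, and semiconcave if $-c$ is semiconvex.

\begin{Def}\label{def:cut}
The cut locus $\Cut(x)$ is the set of points having no neighborhood on which $c$ is smooth. We write $y\in\CutOpt(x)$ if $y\neq x$ and some minimizer from $x$ to $y$ cannot be prolonged as a minimizer, and $y\in\Abn(x)$ if some minimizer from $x$ to $y$ is abnormal.
\end{Def}

\begin{Def}\label{def:sc}
We write $y\in\SC^+_\loc(x)$, respectively $y\in\SC^-_\loc(x)$, if $c$ is semiconvex, respectively semiconcave, on no neighborhood of $y$. In a chart around $y$ set
$$\Delta_y(\xi):=c(y+\xi)+c(y-\xi)-2c(y)\,.$$
We write $y\in\SC^+_\pt(x)$, respectively $y\in\SC^-_\pt(x)$, if in every chart
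$$\liminf_{\xi\to0}\frac{\Delta_y(\xi)}{|\xi|^2}=-\infty\,,\qquad\mbox{respectively}\qquad \limsup_{\xi\to0}\frac{\Delta_y(\xi)}{|\xi|^2}=+\infty\,.$$
\end{Def}

Clearly $\SC^\pm_\pt(x)\subseteq\SC^\pm_\loc(x)\subseteq\Cut(x)$. If $c$ is Lipschitz near $y$, a change of chart alters second differences only by $O(|\xi|^2)$, so that one chart suffices.

The questions of \citet[(28)--(30)]{BR19} are whether
\begin{align}
\CutOpt(x)&=\SC^+(x)\,,\tag{Q1}\label{Q1}\\
\Abn(x)&=\SC^-(x)\,,\tag{Q2}\label{Q2}\\
\Cut(x)&=\CutOpt(x)\cup\Abn(x)\,,\tag{Q3}\label{Q3}\\
\Cut(x)&=\SC^+(x)\cup\SC^-(x)\,.\tag{Q4}\label{Q4}
\end{align}
They were printed with the pointwise sets. A later addendum, reported by \citet[Section 1]{LZ21}, replaces these by the local ones. We treat both readings. For ideal structures the identities hold away from $x$, and $\SC^-_\loc(x)\subseteq\Abn(x)$ is always true \citep{CR08}. Beyond the ideal case, \citet{LZ21} proved \eqref{Q3} in all step-two Carnot groups, and the local form of \eqref{Q2} in the subclass of so-called GM-groups.

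Our first result needs no hypothesis on abnormal minimizers, on the step or on analyticity.

\begin{Th}\label{th:local}
$\Cut(x)=\SC^+_\loc(x)$. In particular, the local form of \eqref{Q4} always holds.
\end{Th}

The pointwise statement is more delicate.

\begin{Th}\label{th:point}
Let $c$ be Lipschitz near $y$.
\begin{enumerate}
\item[(i)] $y\in\Cut(x)$ if and only if $y\in\SC^+_\pt(x)\cup\SC^-_\pt(x)$.
\item[(ii)] If $M$ and $X_1,\dots,X_m$ are real analytic and $y\in\CutOpt(x)$, then $y\in\SC^+_\pt(x)$.
\end{enumerate}
\end{Th}

For structures of step two, $c$ is locally Lipschitz on $M$, see \citet{AL09} and \citet[Corollary 12.14]{ABB20}. Thus both parts apply at every point of every step-two Carnot group. There, one inclusion in each of \eqref{Q1} and \eqref{Q2} is valid. The opposite inclusions are not.

\begin{Th}\label{th:carnot}
There are a step-two Carnot group of dimension ten and points $x\neq y$ in it with
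$$y\in\SC^+_\pt(x)\setminus\CutOpt(x)\qquad\mbox{and}\qquad y\in\Abn(x)\setminus\SC^-_\pt(x)\,.$$
\end{Th}

\begin{Th}\label{th:smooth}
For each of the following relations there are a structure on $\RR^4$ as in Assumption \ref{as:global} and points $x\ne y$ satisfying it:
$$\mbox{(i)}\quad y\in\Cut(x)\setminus\big(\CutOpt(x)\cup\Abn(x)\big)\,,\qquad\quad\mbox{(ii)}\quad y\in\Abn(x)\setminus\SC^-_\loc(x)\,.$$
\end{Th}

Hence \eqref{Q1}, \eqref{Q2} and \eqref{Q3} fail in either reading.

The positive results rest on the principle, familiar from \citet{CMS01}, that a second minimizer or a degenerate second variation makes $c$ \emph{infinitely concave}. To see this one compares $c$ with the energies of nearby curves. Along an abnormal minimizer, however, the endpoints of these curves cannot be prescribed to first order. Moreover, its endpoint is automatically conjugate, so absence of conjugate points is not the right notion of nondegeneracy.

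We therefore allow the comparison curves to miss their target and pay for the error with the Lipschitz constant. For the two points $y\pm\xi$ we use two unrelated variations whose errors in the abnormal directions cancel. This gives inequality \eqref{eq:key} below. Applied once, it shows that a lower bound on second differences makes the minimizer unique and nondegenerate in a suitable sense.

It then remains to exclude that this minimizer is abnormal. For Theorem \ref{th:local} this is done by invariance of domain. For Theorem \ref{th:point} we compute the derivative of $c$ in the abnormal directions and apply \eqref{eq:key} a second time, at a generic such direction.

The examples are built in Section \ref{sec:ex}. Section \ref{sec:disc} collects some consequences and says what is left open.

\section{The Endpoint Map}\label{sec:end}

Let $\cH:=L^2([0,1],\RR^m)$. For $u$ in an open subset of $\cH$, the solution $\gamma_u$ of $\dot\gamma=\sum u_iX_i(\gamma)$, $\gamma(0)=x$, exists on $[0,1]$. With $E(u):=\gamma_u(1)$ and $J(u):=\frac12\|u\|^2$ we have
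$$c(y)=\min\{J(u)\;;\;E(u)=y\}\,.$$
A control attaining this minimum is a \emph{minimizer for $y$}. Minimizers correspond bijectively to shortest curves of constant speed. A control $u$ is \emph{regular} if $dE_u$ is onto, and \emph{abnormal} otherwise. A covector $\lambda\in T^*_{E(u)}M$ is a \emph{multiplier} of $u$ if $u=dE_u^*\lambda$. By Lagrange's rule every regular minimizer has one.

We always work in a chart around the point $y$ under consideration and identify vectors and covectors with elements of $\RR^n$. On $T^*M$ put $h_i:=\langle\cdot,X_i\rangle$ and $H:=\frac12\sum h_i^2$, with Hamiltonian vector fields $\vec h_i$ and $\vec H$.

\begin{Proper}
We use the following standard facts, see \citet[Chapters 4, 8 and 11]{ABB20}.
\end{Proper}
\begin{enumerate}
\item[2.1.1:] $E$ is smooth and $D^2E_u$ is given by a bounded kernel on $[0,1]^2$. In particular, $D^2E_u(w_k,w_k)\to D^2E_u(w,w)$ whenever $w_k\rightharpoonup w$ weakly in $\cH$.
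\item[2.1.2:] If $u_k$ are minimizers for points $y_k\to y$, then a subsequence converges in norm to a minimizer for $y$.
\item[2.1.3:] For $\eta\in T^*_{E(u)}M$, the solution $\psi$ of $\dot\psi=\sum u_i\vec h_i(\psi)$ with $\psi(1)=\eta$ is a lift of $\gamma_u$. It depends linearly on $\eta$, and
$$(dE_u^*\eta)_i(t)=h_i(\psi(t))\,.$$
\item[2.1.4:] If $\lambda$ is a multiplier of $u$ and $y=E(u)$, then this lift is an integral curve of $\vec H$. Consequently $(y,\lambda)$ determines $u$, and $e^{-\vec H}(y,\lambda)\in T^*_xM$.
\end{enumerate}

We also need an infinitesimal version of Property 2.1.4.

\begin{Lem}\label{lem:jacobi}
Let $\eta\in\RR^n$ and $w\in\ker dE_u$ satisfy $\langle w,\delta\rangle=\eta\cdot D^2E_u(w,\delta)$ for all $\delta\in\cH$. Then $w=0$.
\end{Lem}

\begin{proof}
Let $\psi^\eps$ be the lift from Property 2.1.3 for the control $u+\eps w$ and the terminal value $(E(u+\eps w),\eta)$. Set $\zeta:=\partial_\eps\psi^\eps|_{\eps=0}$. Since $dE_uw=0$, we have $\zeta(1)=0$. In local coordinates on $T^*M$,
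$$\dot\zeta=\sum_i u_i\,D\vec h_i(\psi^0)\,\zeta+\sum_i w_i\,\vec h_i(\psi^0)\,.$$
The hypothesis says $w=\partial_\eps(dE^*_{u+\eps w}\eta)|_{\eps=0}$, that is, $w_i=dh_i(\zeta)$. So $\zeta$ solves a homogeneous linear equation with integrable coefficients. Hence $\zeta\equiv0$ and $w=0$.
\end{proof}

\section{Second Differences, First Order Terms}\label{sec:first}

In Sections \ref{sec:first}--\ref{sec:abn} the function $c$ is $L$-Lipschitz near $y$. For a minimizer $u$ for $y$ we set
$$N:=\ker dE_u\,,\qquad I:=dE_u(\cH)\,,\qquad Z:=I^\perp=\ker dE_u^*\,.$$
Thus $u$ is regular if and only if $Z=0$. For $u'$ near $u$ and $y'$ near $y$, the inequality $c(E(u'))\le J(u')$ gives
\begin{equation}\label{eq:penalty}
c(y')\le J(u')+L\,|E(u')-y'|\,.
\end{equation}
This is the exact penalization device of nonsmooth optimization, cf.\ \citet{Cla83}. In particular, for all $w\in\cH$ and small $\eps$ of either sign,
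\begin{equation}\label{eq:first}
c(y+\eps\, dE_uw)\le c(y)+\eps\langle u,w\rangle+O(\eps^2)\,.
\end{equation}
Taking $w\in N$ shows $u\perp N$. Therefore $u$ has a unique multiplier $\lambda$ lying in $I$, and the set of all its multipliers is $\lambda+Z$. From now on $\lambda$ denotes this particular one.

\begin{Lem}\label{lem:unique}
If $y\notin\SC^+_\pt(x)$, then there is only one minimizer for $y$.
\end{Lem}

\begin{proof}
Let $u_1,u_2$ be minimizers, with data $I_j,Z_j,\lambda_j$. For $v\in I_1\cap I_2$, \eqref{eq:first} yields
$$\Delta_y(\eps v)\le\eps\,(\lambda_1-\lambda_2)\cdot v+O(\eps^2)$$
for both signs of $\eps$. The left-hand side is bounded below by a multiple of $-\eps^2$, so $(\lambda_1-\lambda_2)\cdot v=0$. Thus $\lambda_1-\lambda_2\in(I_1\cap I_2)^\perp=Z_1+Z_2$. This means that $u_1$ and $u_2$ have a common multiplier, and $u_1=u_2$ by Property 2.1.4.
\end{proof}

\section{Second Differences, Second Order Terms}\label{sec:second}

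Fix a minimizer $u$ for $y$ and let $\Pi:\RR^n\to Z$ be the orthogonal projection. As in the second variation theory of abnormal curves \citep{AS96}, we split the second order information into two symmetric bilinear maps on $\cH$:
$$Q(w,\delta):=\langle w,\delta\rangle-\lambda\cdot D^2E_u(w,\delta)\in\RR\,,\qquad R(w,\delta):=\Pi\, D^2E_u(w,\delta)\in Z\,.$$
We abbreviate $Q(w):=Q(w,w)$ and $R(w):=R(w,w)$. With $\eta=\lambda+\tau$, Lemma \ref{lem:jacobi} reads
\begin{equation}\label{eq:jacobi}
w\in N\,,\quad\tau\in Z\,,\quad Q(w,\cdot)=\tau\cdot R(w,\cdot)\mbox{ on }\cH\qquad\Longrightarrow\qquad w=0\,.
\end{equation}

\begin{Lem}\label{lem:upper}
Let $w\in\cH$, $v=dE_uw$ and $z\in Z$. Then, as $\eps\searrow0$,
$$c\Big(y+\eps v+\frac{\eps^2}2z\Big)\le c(y)+\eps\,\lambda\cdot v+\frac{\eps^2}2\big(Q(w)+L\,|R(w)-z|\big)+O(\eps^3)\,.$$
\end{Lem}

\begin{proof}
Choose $w'$ with $dE_uw'=R(w)-D^2E_u(w,w)\in I$ and set $u_\eps:=u+\eps w+\frac{\eps^2}2w'$. Then
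$$E(u_\eps)=y+\eps v+\frac{\eps^2}2R(w)+O(\eps^3)\,.$$
Since $\lambda\perp Z$, we have $\langle u,w'\rangle=-\lambda\cdot D^2E_u(w,w)$. Therefore $J(u_\eps)=c(y)+\eps\,\lambda\cdot v+\frac{\eps^2}2Q(w)+O(\eps^3)$, and \eqref{eq:penalty} applies.
\end{proof}

\begin{Cor}\label{cor:key}
Assume $\Delta_y(\xi)\ge-C|\xi|^2$ for small $\xi$. If $w_1,w_2\in\cH$ satisfy $dE_uw_1=\pm\, dE_uw_2$, then
\begin{equation}\label{eq:key}
Q(w_1)+Q(w_2)+L\,|R(w_1)+R(w_2)|\ \ge\ -2C\,|dE_uw_1|^2\,.
\end{equation}
\end{Cor}

\begin{proof}
As $Q$ and $R$ are even, we may assume $v:=dE_uw_1=-dE_uw_2$. Put $z:=R(w_1)$ and add the estimates of Lemma \ref{lem:upper} for $(w_1,z)$ and for $(w_2,-z)$. This bounds $\Delta_y(\eps v+\frac{\eps^2}2z)$ from above by $\frac{\eps^2}2$ times the left-hand side of \eqref{eq:key}, up to $O(\eps^3)$. Divide by $\frac{\eps^2}2$ and let $\eps\searrow0$.
\end{proof}

\begin{Def}
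The minimizer $u$ is \emph{nondegenerate} if $Q(w)>0$ for all $w\in N\setminus\{0\}$ with $R(w)=0$.
\end{Def}

\begin{Prop}\label{prop:nondeg}
If $y\notin\SC^+_\pt(x)$, then the minimizer for $y$ is unique and nondegenerate.
\end{Prop}

\begin{proof}
Uniqueness is Lemma \ref{lem:unique}. Suppose $0\neq w\in N$, $R(w)=0$ and $Q(w)\le0$. If the functional $Q(w,\cdot)$ vanished on the kernel of $R(w,\cdot):\cH\to Z$, it would be of the form $\tau\cdot R(w,\cdot)$, contrary to \eqref{eq:jacobi}. So there is $\delta\in\cH$ with $R(w,\delta)=0$ and $Q(w,\delta)=-1$. For $K>0$ and $w_1=w_2=Kw+\delta$, inequality \eqref{eq:key} gives
$$-4K+2Q(\delta)+2L\,|R(\delta)|\ge-2C\,|dE_u\delta|^2\,,$$
which is false for large $K$.
\end{proof}

For regular minimizers, nondegeneracy has the following well-known consequence, cf.\ \citet{RT05} and \citet{Agr09}. We include the short proof.

\begin{Lem}\label{lem:smooth}
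If the minimizer $u$ for $y$ is unique, nondegenerate and regular, then $y\notin\Cut(x)$.
\end{Lem}

\begin{proof}
Consider $F(u',\lambda'):=(u'-dE_{u'}^*\lambda',E(u'))$. By Property 2.1.1, $dF_{(u,\lambda)}$ is a compact perturbation of the identity of $\cH\times\RR^n$. If $(w,\mu)$ lies in its kernel, then $w\in N$ and $Q(w,\cdot)=\mu\cdot dE_u$, so $Q(w)=0$. Since $Z=0$, we get $w=0$ and then $\mu=0$. Thus $F$ is a diffeomorphism near $(u,\lambda)$.

By Property 2.1.2, any minimizer $u'$ for a point $y'$ near $y$ is near $u$. Hence it is regular, and its multiplier $\lambda'$ is near $\lambda$. Therefore $(u',\lambda')=F^{-1}(0,y')$, and $c(y')=J(u')$ is smooth in $y'$.
\end{proof}

\section{Derivatives in Abnormal Directions}\label{sec:abn}

For abnormal minimizers the inverse function theorem is replaced by a compactness argument.

\begin{Lem}\label{lem:stable}
Let $u$ be nondegenerate. Let $u_k\to u$ be controls with multipliers $\lambda_k\to\lambda$, and assume that every $\tau\in Z$ is a limit of covectors $\tau_k\in\ker dE^*_{u_k}$. Then there is no sequence $u_k'\to u$ with $r_k:=\|u'_k-u_k\|>0$ and
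$$E(u'_k)=E(u_k)+o(r_k^2)\,,\qquad J(u'_k)\le J(u_k)+o(r_k^2)\,.$$
\end{Lem}

\begin{proof}
Otherwise write $u'_k=u_k+r_kw_k$ and pass to a subsequence with $w_k\rightharpoonup w$, so that $\|w\|\le1$. Taylor's formula and Property 2.1.1 give
$$dE_{u_k}w_k+\frac{r_k}2D^2E_u(w,w)=o(r_k)\,.$$
In the limit, $w\in N$. Pairing with $\tau_k$ shows $R(w)=0$. Pairing with $\lambda_k$ shows
$$J(u'_k)-J(u_k)=r_k\langle u_k,w_k\rangle+\frac{r_k^2}2=\frac{r_k^2}2\big(1-\lambda\cdot D^2E_u(w,w)\big)+o(r_k^2)\,.$$
Hence $\lambda\cdot D^2E_u(w,w)\ge1$. So $w\ne0$ and $Q(w)\le0$, a contradiction.
\end{proof}

\begin{Lem}\label{lem:derivative}
Let the minimizer $u$ for $y$ be unique and nondegenerate. Then for every $z\in Z$ the minimum
$$g(z):=\min\{Q(w)\;;\;w\in N\,,\ R(w)=z\}$$
exists, and $c(y+sz)=c(y)+s\,g(z)+o(s)$ as $s\searrow0$. In particular, $g$ is $L$-Lipschitz.
\end{Lem}

\begin{proof}
Let $\eps_k\searrow0$ and let $u'_k$ be minimizers for $y_k:=y+\frac{\eps_k^2}2z$. By Property 2.1.2, $u_k'\to u$. Both $E(u'_k)-E(u)$ and $J(u'_k)-J(u)$ are $O(\eps_k^2)$. So Lemma \ref{lem:stable}, with $u_k=u$, shows that $w_k:=(u'_k-u)/\eps_k$ is bounded. Along a subsequence $w_k\rightharpoonup w$, and
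$$dE_uw_k+\frac{\eps_k}2D^2E_u(w,w)=\frac{\eps_k}2z+o(\eps_k)\,.$$
It follows that $w\in N$ and, applying $\Pi$, that $R(w)=z$. Pairing with $\lambda$ gives
$$\frac2{\eps_k^2}\big(c(y_k)-c(y)\big)=\|w_k\|^2-\lambda\cdot D^2E_u(w,w)+o(1)\,.$$
The lower limit of this quantity is at least $Q(w)$. By Lemma \ref{lem:upper}, its upper limit is at most $Q(\tilde w)$ for every $\tilde w\in N$ with $R(\tilde w)=z$. Thus $w$ attains the minimum and the limit equals $g(z)$. As the sequence $\eps_k$ was arbitrary, the expansion follows. Finally, directional derivatives of an $L$-Lipschitz function are $L$-Lipschitz in the direction.
\end{proof}

We know nothing about the dependence of the minimizing $w$ on $z$. The next observation makes up for this.

\begin{Lem}\label{lem:select}
Let $\dim Z\geq1$ and let $W:Z\to\cH$ be an arbitrary map. Then almost every $z\in Z$ has the following property. For each $\zeta\in Z$ there are points $z_\eps=z+\eps\zeta+o(\eps)$ with $W(z_\eps)\to W(z)$ as $\eps\searrow0$.
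\end{Lem}

\begin{proof}
Let $(B_j)$ be a countable base of the topology of $\cH$ and $A_j:=W^{-1}(B_j)$. By Lebesgue's theorem, almost every $z$ is a density point of each closed set $\overline{A_j}$ that contains it. For such $z$ we have $\operatorname{dist}(z+\eps\zeta,A_j)=o(\eps)$ whenever $W(z)\in B_j$. A diagonal choice yields $z_\eps$.
\end{proof}

\begin{Prop}\label{prop:regular}
If $y\notin\SC^+_\pt(x)\cup\SC^-_\pt(x)$, then the minimizer for $y$ is regular.
\end{Prop}

\begin{proof}
Assume $Z\neq0$. By Proposition \ref{prop:nondeg}, Lemma \ref{lem:derivative} applies. Since $\Delta_y(sz)=O(s^2)$, the function $g$ is odd. For each $z\in Z$ choose $W(z)\in N$ with $R(W(z))=z$ and $Q(W(z))=g(z)$.

By Rademacher's theorem and Lemma \ref{lem:select}, we find $z\ne0$ such that $g$ is differentiable at $z$ and both $z$ and $-z$ have the property in Lemma \ref{lem:select}. Let $\tau\in Z$ be the gradient of $g$ at $z$. As $g$ is odd, $\tau$ is also its gradient at $-z$. Set $w_\pm:=W(\pm z)$ and $Q_\tau:=Q-\tau\cdot R$.

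Fix $\delta\in\cH$ and two signs $\sigma_+,\sigma_-\in\{1,-1\}$. Choose
$$z^\pm_\eps=\pm z-2\eps\sigma_\pm R(w_\pm,\delta)+o(\eps)\qquad\mbox{with}\qquad W(z_\eps^\pm)\to w_\pm\,,$$
and put $w^\pm_\eps:=W(z^\pm_\eps)+\eps\sigma_\pm\delta$. Then
\begin{align*}
dE_uw_\eps^\pm&=\eps\sigma_\pm\, dE_u\delta\,,\\
R(w^\pm_\eps)&=z_\eps^\pm+2\eps\sigma_\pm R(w_\pm,\delta)+o(\eps)=\pm z+o(\eps)\,,\\
Q(w^\pm_\eps)&=g(z_\eps^\pm)+2\eps\sigma_\pm Q(w_\pm,\delta)+o(\eps)=\pm g(z)+2\eps\sigma_\pm Q_\tau(w_\pm,\delta)+o(\eps)\,.
\end{align*}
We insert $w_\eps^+$ and $w_\eps^-$ in \eqref{eq:key}. The terms of order zero cancel and the right-hand side is $O(\eps^2)$. Hence
$$\sigma_+Q_\tau(w_+,\delta)+\sigma_-Q_\tau(w_-,\delta)\ge0\,.$$
Since the signs and $\delta$ are arbitrary, $Q_\tau(w_+,\cdot)=0$. Now \eqref{eq:jacobi} gives $w_+=0$, contradicting $R(w_+)=z\neq0$.
\end{proof}

\section{Conclusion of the Proofs}

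\begin{proof}[Proof of Theorem \ref{th:point}]
(i) Outside $\Cut(x)$ second difference quotients are bounded. The converse is the combination of Propositions \ref{prop:nondeg} and \ref{prop:regular} with Lemma \ref{lem:smooth}.

(ii) Let $y\ne x$ and $y\notin\SC^+_\pt(x)$. By Proposition \ref{prop:nondeg} the minimizer $u$ is unique and nondegenerate. Let $\psi$ be the integral curve of $\vec H$ with $\psi(1)=(y,\lambda)$, continued slightly beyond time $1$. Let $\gamma$ be its projection and $\bar u_i:=h_i\circ\psi$. These are analytic, and $\bar u=u$ on $[0,1]$. For $T>1$ near $1$, the control $u^T(t):=T\bar u(Tt)$ ends at $\gamma(T)$ and has the multiplier $T\psi(T)$. As $T\searrow1$, control and multiplier converge to $u$ and $\lambda$.

Given $\tau\in Z$, let $\omega$ be the lift of $\gamma$ solving $\dot\omega=\sum\bar u_i\vec h_i(\omega)$ with $\omega(1)=(y,\tau)$. The functions $h_i\circ\omega$ are analytic, and by Property 2.1.3 they vanish on $[0,1]$. So they vanish identically. Thus $\omega(T)\in\ker dE^*_{u^T}$, and $\omega(T)\to\tau$.

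Suppose that $u^{T_k}$ is not a minimizer for some sequence $T_k\searrow1$. Minimizers $u_k'$ for $\gamma(T_k)$ then satisfy $J(u'_k)<J(u^{T_k})$, and they converge to $u$ by Property 2.1.2. This contradicts Lemma \ref{lem:stable} with $u_k=u^{T_k}$. Hence $\gamma$ minimizes beyond $y$, and $y\notin\CutOpt(x)$.
\end{proof}

The next proof combines the fact that subgradients of $c$ are multipliers, see \citet{RT05}, with the parametrization of monotone graphs by \citet{Min62}.

\begin{proof}[Proof of Theorem \ref{th:local}]
Let $c+\frac C2|\cdot|^2$ be convex on an open coordinate ball $V$ around $y$. We have to show $y\notin\Cut(x)$. The function $c$ is Lipschitz near $y$ and $y\notin\SC^+_\pt(x)$. By Proposition \ref{prop:nondeg} and Lemma \ref{lem:smooth}, it suffices to prove that the minimizer $u$ for $y$ has $Z=0$.

For $y'\in V$, let $\partial c(y')$ be the nonempty compact set of all $p\in\RR^n$ with
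$$c(y'')\ge c(y')+p\cdot(y''-y')-\frac C2|y''-y'|^2\qquad\mbox{for all }y''\in V\,.$$
Let $p\in\partial c(y')$ and let $u'$ be a minimizer for $y'$. Since $J\ge c\circ E$, the function $J-p\cdot E+\frac C2|E-y'|^2$ has a local minimum at $u'$. Thus $p$ is a multiplier of $u'$. In particular,
$$e^{-\vec H}(y',p)\in T^*_xM\qquad\mbox{and}\qquad\partial c(y)\subseteq\lambda+Z\,.$$

Fix $p_0\in\partial c(y)$. For $\eta$ in a small ball around $\eta_0:=p_0+(C+1)y$, the strongly convex function
$$y'\mapsto c(y')+\frac{C+1}2|y'|^2-\eta\cdot y'$$
has a unique minimum point $y(\eta)\in V$. It depends continuously on $\eta$, we have $y(\eta_0)=y$, and $p(\eta):=\eta-(C+1)y(\eta)$ lies in $\partial c(y(\eta))$. Hence
$$\Phi(\eta):=e^{-\vec H}\big(y(\eta),p(\eta)\big)$$
is a continuous injective map from a ball in $\RR^n$ to $T_x^*M$. By invariance of domain, its image is a neighborhood of $\Phi(\eta_0)$ in $T^*_xM$.

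For $\tau\in Z$, also $p_0+\tau$ is a multiplier of $u$, so $e^{-\vec H}(y,p_0+\tau)\in T^*_xM$. If $\tau$ is small, this covector equals some $\Phi(\eta)$, and then $p_0+\tau\in\partial c(y)$. We have shown that the nonempty compact set $\partial c(y)$ is open in the affine space $\lambda+Z$. This forces $Z=0$.
\end{proof}

\section{Counterexamples}\label{sec:ex}

\paragraph{A step-two Carnot group.}
Let $P_1,P_2,P_3$ be the Pauli matrices. They form a real basis of the traceless Hermitian $2\times2$ matrices, with $P_jP_k+P_kP_j=2\delta_{jk}\mathrm{Id}$. We consider the step-two Carnot group
$$G=\CC\times\CC^2\times\RR\times\RR^3\ni(a,b,s,z)\,,\qquad x=0\,,$$
whose horizontal curves are given by
$$\dot s=\Imag(\bar a\dot a)+2\Imag(b^*\dot b)\,,\qquad\dot z_j=\Imag(b^*P_j\dot b)\,,$$
with control $u=(\dot a,\dot b)$. The four skew forms involved are linearly independent, so the structure is bracket generating. For paths $a,b$ on $[0,1]$ starting at $0$, write
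$$A(a):=\int\Imag(\bar a\dot a)\,,\qquad S(b):=\int\Imag(b^*\dot b)\,,\qquad z_j(b):=\int\Imag(b^*P_j\dot b)\,.$$
If $b$ is a loop with $\dot b=\sum_{k\ne0}\beta_ke^{2\pi ikt}$, then for every Hermitian matrix $P$
\begin{equation}\label{eq:fourier}
\int\Imag(b^*P\dot b)=\sum_{k\neq0}\frac{\beta_k^*P\beta_k}{2\pi k}\,.
\end{equation}
So $\|\dot b\|^2\ge2\pi S(b)$, with equality for loops of frequency one. Likewise $\|\dot\alpha\|^2\ge2\pi A(\alpha)$ for loops $\alpha$ in $\CC$. The example rests on the fact that the constraint $z(b)=0$ raises the constant. As in \citet{Bro82}, the reason is that two independent planes cannot both use the lowest frequency.

\begin{Lem}\label{lem:gap}
Every loop $b$ with $z(b)=0$ satisfies $\|\dot b\|^2\ge3\pi S(b)$.
\end{Lem}

\begin{proof}
Choose a unitary basis $e_1,e_2$ of $\CC^2$ with $e_2^*\beta_1=0$, and set $S_j:=\sum_k|e_j^*\beta_k|^2/(2\pi k)$. Since $e_1e_1^*-e_2e_2^*$ is traceless, \eqref{eq:fourier} gives $S_1=S_2=S(b)/2$. Comparing termwise, $\|\dot b\|^2\ge2\pi S_1+4\pi S_2$.
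\end{proof}

\begin{proof}[Proof of Theorem \ref{th:carnot}]
Consider the unit speed horizontal curve
$$\gamma(T):=\big(i(1-e^{iT}),\,0,\,T-\sin T,\,0\big)\,.$$
Put $a_T(t):=i(1-e^{iTt})$, so that $u:=(\dot a_T,0)$ ends at $y:=\gamma(T)$.

Step 1: For $0<T<3\pi/2$, $u$ is the only minimizer for $y$.
Let $\mathcal F(a):=\|\dot a\|^2-TA(a)$. Since $\ddot a_T=iT\dot a_T$, the first variation of $\mathcal F$ at $a_T$ vanishes on loops $\alpha$. Hence $\mathcal F(a_T+\alpha)=\mathcal F(a_T)+\mathcal F(\alpha)$. Any competitor is of the form $(a_T+\alpha,b)$ with loops $\alpha$ and $b$, where $z(b)=0$ and $A(a_T+\alpha)+2S(b)=A(a_T)$. By Lemma \ref{lem:gap}, its control $u'$ satisfies
$$\|u'\|^2-\|u\|^2=\mathcal F(\alpha)+\|\dot b\|^2-2TS(b)\ge\Big(1-\frac T{2\pi}\Big)\|\dot\alpha\|^2+\Big(1-\frac{2T}{3\pi}\Big)\|\dot b\|^2\,.$$
This proves the claim. In particular $y\notin\CutOpt(x)$ for these $T$.

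Step 2: We compute the first order data of $u$.
Let $e_s$ be the unit vector in the direction $s$. Variations of $a$ and $b$ move $a(1)$ and $b(1)$ freely and, as $b\equiv0$, do not move $z$ to first order. A loop $\alpha$ moves the endpoint by $2\int\Imag(\bar\alpha\dot a_T)\,e_s$, which is nonzero for some $\alpha$. So $I=\{z=0\}$, and $y\in\Abn(x)$. The vanishing of the first variation of $\mathcal F$ says $\lambda\cdot e_s=T/2$.

Step 3: Let $\pi<T<3\pi/2$ and let $\xi=v+z$ be small, with $v\in I$ and $z\in Z=\RR^3$.
The matrix $\pi(|z|\,\mathrm{Id}+\sum z_jP_j)$ has eigenvalues $2\pi|z|$ and $0$, so it equals $\beta\beta^*$ for some $\beta\in\CC^2$. For $w:=(0,\beta e^{2\pi it})$, formula \eqref{eq:fourier} yields
$$\|w\|^2=2\pi|z|\,,\qquad J(u+w)=c(y)+\pi|z|\,,\qquad E(u+w)=y+2|z|e_s+z\,.$$
Choose $w'$ with $dE_uw'=v-2|z|e_s$ and $\|w'\|=O(|\xi|)$. Since $E$ and $J$ are quadratic polynomials, up to errors $O(|\xi|\,|z|^{1/2}+|\xi|^2)$ we have
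$$E(u+w+w')=y+\xi\,,\qquad J(u+w+w')=c(y)+\lambda\cdot\xi-(T-\pi)|z|\,.$$
As $G$ has step two, $c$ is Lipschitz near $y$ and \eqref{eq:penalty} applies. Absorbing $|\xi|\,|z|^{1/2}$ by Young's inequality, we obtain, for some $C$,
\begin{equation}\label{eq:kink}
c(y+\xi)\le c(y)+\lambda\cdot\xi-\frac{T-\pi}2\,|z|+C|\xi|^2\,.
\end{equation}
Thus $\Delta_y(\xi)\le-(T-\pi)|z|+2C|\xi|^2$. This shows $y\notin\SC^-_\pt(x)$ and, taking $\xi=z$, also $y\in\SC^+_\pt(x)$.
\end{proof}

\paragraph{Merging minimizers.}
In nonanalytic structures, normal geodesics can branch where the rank of the endpoint map jumps, as found by \citet{MR20}. We run this mechanism backwards in time, so that several minimizers merge before they reach $y$.

Fix smooth functions $\varphi,\chi_1,\chi_2$ on $\RR$ as follows.
\begin{itemize}
\item $0\le\varphi\le1$, with $\varphi=1$ on $(-\infty,3]$ and $\varphi=0$ on $[4,\infty)$.
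\item $\chi_1\ge0$ is supported in $(1,2)$ and has integral $1$.
\item $\chi_2\ge0$ is even, supported in $(-2,2)$ and equal to $1$ on $[-1,1]$.
\end{itemize}
Put $\chi(s,r):=\chi_1(s)\chi_2(r)$ and fix $\theta>0$ with $\theta\,(10+500\sup|\partial_r\chi|)<\pi$. For $\kappa\in[0,5]$ let $\rho:=1/(1+\kappa\chi)$, and consider on $\RR^4\ni(s,r,q,z)$ the fields
$$X_1=\rho(s,r)\,\partial_s\,,\quad X_2=\varphi(s)\,\partial_r\,,\quad X_3=\partial_q\,,\quad X_4=\theta q\,\partial_r\,,\quad X_5=r\,\partial_z\,.$$
They are bracket generating and grow at most linearly, so Assumption \ref{as:global} holds. Let $x:=0$, $y_T:=(T,0,0,0)$ and $y:=y_5$. We call a curve from $x$ \emph{planar} if it uses only $X_1$ and $X_2$.

Let $D$ be the least length of a planar curve to $y_4$. Going around the support of $\chi$, through $(s,r)=(0,2)$, $(3,2)$ and $(3,0)$, shows $D\le8$. On the other hand, for any curve from $x$ staying in $\{|r|\le1\}$ and ending at a point with $s\ge2$,
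\begin{equation}\label{eq:slow}
\int_0^1u_1=\int_0^1\big(1+\kappa\chi_1(s(t))\big)\,\dot s(t)\,dt=s(1)+\kappa\,.
\end{equation}

\begin{Lem}\label{lem:planar}
Every curve from $x$ with $r\not\equiv0$ is regular, and planar curves with $r\equiv0$ are abnormal. For $4\le T\le6$, all minimizers for $y_T$ are planar and $d(x,y_T)=D+T-4$. In particular, $y\notin\CutOpt(x)$.
\end{Lem}

\begin{proof}
The variables $(s,r,q)$ form a control system on their own, driven by $X_1,\dots,X_4$. Its fields span $\RR^3$ at the origin, so by Property 2.1.3 its endpoint map is a submersion. A variation of $u_5$ by $\delta$ moves only $z$, by $\int r\delta$. This gives the first assertion. If $r\equiv0$ and $u_5=0$, then $z(1)=\int ru_5$ is stationary, which gives the second.

Along planar curves $r$ is constant as long as $s\geq4$. So their least length to $y_T$ is $D+T-4\le10$. A minimizer for $y_T$ has $u_5=0$, since setting $u_5$ to zero keeps the endpoint. It is therefore a minimizer of the system in $(s,r,q)$, and it lifts to a trajectory of the Hamiltonian
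$$\tfrac12\big(\rho^2p_s^2+\varphi^2p_r^2+p_q^2+\theta^2q^2p_r^2\big)$$
on a level at most $50$. Hence $|p_r(0)|\le10$ and $|\dot p_r|=\rho^2p_s^2\,|\partial_r\log\rho|\le500\sup|\partial_r\chi|$. By the choice of $\theta$, we have $\theta|p_r|<\pi$ on $[0,1]$. Since $\ddot q=-\theta^2p_r^2q$ and $q(0)=q(1)=0$, Wirtinger's inequality gives $q\equiv0$. So the minimizer is planar. The formula for $d(x,y_T)$ shows that every minimizer for $y_5$ can be prolonged along the $s$-axis to $y_6$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:smooth}]
(i) Take $\kappa=5$. By \eqref{eq:slow}, curves to $y$ with $r\equiv0$ have length at least $10$, whereas $d(x,y)=D+1\le9$. So all minimizers have $r\not\equiv0$, and Lemma \ref{lem:planar} gives $y\notin\CutOpt(x)\cup\Abn(x)$. The reflection $r\mapsto-r$ shows that there are at least two minimizers. Hence $y\in\Cut(x)$, by Lemma \ref{lem:unique}.

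(ii) Step 1: We choose $\kappa$.
Let $\ell(\kappa)$ be the least length of a planar curve to $y_4$ that meets $\{|r|=1\}$. It is attained, by weak compactness of bounded sets of controls. It is continuous in $\kappa$, since passing from $\kappa$ to $\kappa'$ changes lengths at most by the factor $1+|\kappa-\kappa'|\sup\chi$. We have $\ell\le8$, and comparison with the Euclidean length gives $\ell(0)\ge\sqrt{20}>4$. So we can fix $\kappa\in(0,4]$ with $\ell(\kappa)=4+\kappa$. By \eqref{eq:slow}, $D=4+\kappa$. Thus the $s$-axis is a minimizer for $y$, and $y\in\Abn(x)$.

Step 2: Every point $(s,r,0,0)$ near $y$ is reached by a planar curve of length at most $s+\kappa$ that meets $\{|r|\ge\frac12\}$.
Take a curve realizing $\ell(\kappa)$, with constant speed. The planar endpoint map is a submersion, so this curve has a multiplier $(p_s,p_r)$. Its mirror image has the multiplier $(p_s,-p_r)$. The two curves differ, so $p_r\ne0$ by Property 2.1.4. By the implicit function theorem, we can deform them so as to end at $(4,r)$, changing $J$ by $\pm p_rr+O(r^2)$. For small $r$, one of the deformed curves has length at most $4+\kappa$. We append a segment in the direction $\partial_s$.

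Step 3: Every $y'=(s,r,q,z)$ near $y$ has a minimizer that meets $\{|r|\ge\frac1{30}\}$.
Suppose that the minimizer $u'$ does not. Then $|z|\le\|u'_5\|/30$, and with \eqref{eq:slow} we get
$$\|u'\|^2\ge(s+\kappa)^2+q^2+900\,z^2\,.$$
Parametrize the curve from Step 2 with constant speed, and let $\hat r$ be its $r$-coordinate. As $\hat r$ is $10$-Lipschitz, starts at $0$ and reaches modulus $\frac12$, we have $\|\hat r\|^2\ge\frac1{16}\cdot\frac1{40}=\frac1{640}$. Adding the controls $u_3\equiv q$, $u_4=0$ and $u_5=z\hat r/\|\hat r\|^2$, we obtain a control $\hat u$ with $E(\hat u)=y'$ and
$$\|\hat u\|^2\le(s+\kappa)^2+q^2+640\,z^2\,.$$
So $\hat u$ is a minimizer as well, and it meets $\{|r|\ge\frac12\}$.

Step 4: We conclude as in \citet{CR08}.
Consider the minimizers that meet $\{|r|\ge\frac1{30}\}$ and end in a small closed ball around $y$. They form a compact set by Property 2.1.2, and they are regular by Lemma \ref{lem:planar}. Through each of them passes a smooth local right inverse of $E$, on a ball of uniform radius and with uniform $\mathcal C^2$ bounds. Its composition with $J$ touches $c$ from above at the endpoint. By Step 3, $c$ has such an upper support at every point near $y$. Hence $c$ is semiconcave near $y$.
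\end{proof}

\section{Discussion}\label{sec:disc}

\paragraph{The problem of Figalli and Rifford.}
The question in \citet[Section 5.8]{FR10} assumes semiconcavity of the distance, rather than absence of abnormal minimizers. Theorem \ref{th:point}(i) answers it under this assumption, which is needed only near the point in question:

\begin{Cor}
If $c$ is semiconcave near $y$ and is touched from below at $y$ by a function which is twice differentiable at $y$, then $y\notin\Cut(x)$.
\end{Cor}

Indeed, $c$ is then Lipschitz near $y$ and $\Delta_y(\xi)=O(|\xi|^2)$.

\paragraph{Step-two Carnot groups.}
In these groups geodesics are analytic and have unique prolongations, so $\CutOpt(x)$ is the classical set of cut points. Theorems \ref{th:local} and \ref{th:point}, together with \citet{CR08}, give
$$\CutOpt(x)\subseteq\SC^+_\pt(x)\,,\qquad\SC^-_\pt(x)\subseteq\Abn(x)\,,\qquad\SC^+_\pt(x)\cup\SC^-_\pt(x)=\SC^+_\loc(x)=\Cut(x)\,.$$
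By Theorem \ref{th:carnot} both inclusions can be strict. Moreover, by \eqref{eq:kink} the distance can have a concave corner along a whole arc of a uniquely minimizing geodesic. On a Riemannian manifold such a corner requires two minimizers.

\paragraph{What is left open.}
The local form of \eqref{Q4} is proved here in general. Its pointwise form is proved only where $c$ is Lipschitz, and we make no claim at other points, where even independence of the chart is unclear. We also do not know whether analyticity can be dropped from Theorem \ref{th:point}(ii). It is used only to ensure that abnormal covectors survive the prolongation of the geodesic. Finally, the structures in Theorem \ref{th:smooth} are not analytic and have varying rank, as permitted by \citet{BR19}. They say nothing about \eqref{Q3} or the local form of \eqref{Q2} for analytic structures.

\begin{thebibliography}{}

\bibitem[Agrachev(2009)]{Agr09}
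Agrachev, A. (2009).
\newblock Any sub-Riemannian metric has points of smoothness.
\newblock {\em Doklady Mathematics\/}~{\em 79}, 45--47.

\bibitem[Agrachev et~al.(2020)]{ABB20}
Agrachev, A., D.~Barilari, and U.~Boscain (2020).
\newblock {\em A Comprehensive Introduction to Sub-Riemannian Geometry}.
\newblock Cambridge University Press.

\bibitem[Agrachev and Lee(2009)]{AL09}
Agrachev, A. and P.~Lee (2009).
\newblock Optimal transportation under nonholonomic constraints.
\newblock {\em Transactions of the American Mathematical Society\/}~{\em 361}, 6019--6047.

\bibitem[Agrachev and Sarychev(1996)]{AS96}
Agrachev, A. and A.~Sarychev (1996).
\newblock Abnormal sub-Riemannian geodesics: Morse index and rigidity.
\newblock {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire\/}~{\em 13}, 635--690.

\bibitem[Balogh et~al.(2019)]{BKS19}
Balogh, Z.~M., A.~Krist\'aly, and K.~Sipos (2019).
\newblock Jacobian determinant inequality on corank 1 Carnot groups with applications.
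\newblock {\em Journal of Functional Analysis\/}~{\em 277}. arXiv:1701.08831.

\bibitem[Barilari and Rizzi(2019)]{BR19}
Barilari, D. and L.~Rizzi (2019).
\newblock Sub-Riemannian interpolation inequalities.
\newblock {\em Inventiones Mathematicae\/}~{\em 215}, 977--1038.

\bibitem[Brockett(1982)]{Bro82}
Brockett, R.~W. (1982).
\newblock Control theory and singular Riemannian geometry.
\newblock In {\em New Directions in Applied Mathematics}, pp.\ 11--27. Springer.

\bibitem[Cannarsa and Rifford(2008)]{CR08}
Cannarsa, P. and L.~Rifford (2008).
\newblock Semiconcavity results for optimal control problems admitting no singular minimizing controls.
\newblock {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire\/}~{\em 25}, 773--802.

\bibitem[Clarke(1983)]{Cla83}
Clarke, F.~H. (1983).
\newblock {\em Optimization and Nonsmooth Analysis}.
\newblock Wiley.

\bibitem[Cordero-Erausquin et~al.(2001)]{CMS01}
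Cordero-Erausquin, D., R.~J. McCann, and M.~Schmuckenschl\"ager (2001).
\newblock A Riemannian interpolation inequality \`a la Borell, Brascamp and Lieb.
\newblock {\em Inventiones Mathematicae\/}~{\em 146}, 219--257.

\bibitem[Figalli and Rifford(2010)]{FR10}
Figalli, A. and L.~Rifford (2010).
\newblock Mass transportation on sub-Riemannian manifolds.
\newblock {\em Geometric and Functional Analysis\/}~{\em 20}, 124--159.

\bibitem[G\'en\'erau(2020)]{Gen20}
G\'en\'erau, F. (2020).
\newblock Laplacian of the distance function on the cut locus on a Riemannian manifold.
\newblock {\em Nonlinearity\/}~{\em 33}, 3928.

\bibitem[Li and Zhang(2021)]{LZ21}
Li, H.-Q. and Y.~Zhang (2021).
\newblock Sub-Riemannian geometry on some step-two Carnot groups.
\newblock arXiv:2102.09860.

\bibitem[Mietton and Rizzi(2020)]{MR20}
Mietton, T. and L.~Rizzi (2020).
\newblock Branching geodesics in sub-Riemannian geometry.
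\newblock {\em Geometric and Functional Analysis\/}~{\em 30}, 1139--1151.

\bibitem[Minty(1962)]{Min62}
Minty, G.~J. (1962).
\newblock Monotone (nonlinear) operators in Hilbert space.
\newblock {\em Duke Mathematical Journal\/}~{\em 29}, 341--346.

\bibitem[Montanari and Morbidelli(2016)]{MM16}
Montanari, A. and D.~Morbidelli (2016).
\newblock On the lack of semiconcavity of the subRiemannian distance in a class of Carnot groups.
\newblock {\em Journal of Mathematical Analysis and Applications\/}~{\em 444}. arXiv:1508.00997.

\bibitem[Montanari and Morbidelli(2017)]{MM17}
Montanari, A. and D.~Morbidelli (2017).
\newblock On the subRiemannian cut locus in a model of free two-step Carnot group.
\newblock {\em Calculus of Variations and Partial Differential Equations\/}~{\em 56}. arXiv:1608.06431.

\bibitem[Rifford and Tr\'elat(2005)]{RT05}
Rifford, L. and E.~Tr\'elat (2005).
\newblock Morse--Sard type results in sub-Riemannian geometry.
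\newblock {\em Mathematische Annalen\/}~{\em 332}, 145--159.

\end{thebibliography}

\end{document}
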